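\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\tOh}{\tilde{\mathcal{O}}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\dF}{\delta_F}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{Fr\'echet Distance Under Translation:\\
A Simpler and Faster Algorithm via Dominance Orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bringmann, K\"unnemann, and Nusser proved that the discrete Fr\'echet distance
under translation of two planar curves of length $n$ can be computed in time
$\tOh(n^{14/3})$. Most of their proof builds a hierarchical data structure for
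offline dynamic reachability in directed grids.

We give a short proof of the stronger bound $\tOh(n^4)$. The absence of a
monotone path in a grid amounts to reachability in a two-dimensional dominance
order with some additional upward arcs. We show that reachability in such a graph
is again a two-dimensional dominance order, whose coordinates can be found by
depth-first search. A plain recursion over the updates then solves the offline
problem in polylogarithmic amortized time. The resulting algorithm is
deterministic and needs no general position assumption. We also shorten the
reduction behind the conditional lower bound of $n^{4-o(1)}$ of the same authors,
which our algorithm matches.
\end{abstract}

\section{Introduction}

\paragraph{Fr\'echet distance.}
The Fr\'echet distance compares two curves while respecting the order of their
points~\cite{AG95}. In its discrete version, two tokens move forward along the
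vertex sequences of curves $\pi$ and $\sigma$, and we minimize the largest
distance that ever occurs between the tokens. For curves of length $n$, dynamic
programming finds this value in time $\Oh(n^2)$~\cite{EM94}.

\paragraph{Fr\'echet distance under translation.}
To compare shapes regardless of location, one also minimizes over all
translations of $\sigma$. In the plane, Jiang, Xu, and Zhu~\cite{JXZ08} solved
this problem in time $\tOh(n^6)$, where $\tOh$ suppresses factors polylogarithmic
in $n$. Ben Avraham, Kaplan, and Sharir~\cite{BKS15} obtained $\tOh(n^5)$.
Bringmann, K\"unnemann, and Nusser~\cite{BKN21} obtained $\tOh(n^{14/3})$, along
with a conditional lower bound of $n^{4-o(1)}$, and asked for the gap to be
closed. We know of no later improvement or simplification of either bound. The
gap is still treated as open in recent work of Karczmarz and
W{\l}odarczyk~\cite{KW26}.

\paragraph{Our contribution.}
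We give a simpler proof of the main algorithmic theorem
of~\cite[Theorem~1.1]{BKN21}. The same proof yields a better exponent.

\begin{thm}\label{thm:upper}
Given two curves of length $n$ in the plane, their discrete Fr\'echet distance
under translation can be computed deterministically in time $\Oh(n^4\log^5 n)$,
and in particular in time $\tOh(n^{14/3})$.
\end{thm}

For completeness, we also give a shorter proof of the lower
bound~\cite[Theorem~1.2]{BKN21}. The 4-Orthogonal Vectors problem (4-OV) and the
relevant hypotheses are recalled in Section~\ref{sec:prelim}.

\begin{thm}\label{thm:lower}
From a 4-OV instance with $N$ vectors per set in dimension $D$, one can construct
in time $\Oh(ND)$ two planar curves of length $\Oh(ND)$ and a number $\delta$
with the following property: the instance has a solution if and only if the
discrete Fr\'echet distance under translation of the curves is at most $\delta$.
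Hence an $\Oh(n^{4-\gamma})$-time algorithm for this distance, for any
$\gamma>0$, would refute the 4-OV Hypothesis and the Strong Exponential Time
Hypothesis.
\end{thm}

\subsection{Technical Overview}

\paragraph{Previous algorithms.}
For a fixed translation and threshold, record in an $n\times n$ Boolean matrix
which pairs of vertices are close. The Fr\'echet distance is within the threshold
exactly if a monotone path of 1-entries joins two opposite corners. Ben Avraham
et al.~\cite{BKS15} move through all relevant translations using $\Oh(n^4)$
changes of single entries, and spend time $\tOh(n)$ on each. Bringmann et
al.~\cite{BKN21} exploit that the changes are known in advance. They call the
resulting task \emph{Offline Dynamic Grid Reachability} and solve it in amortized
time $\tOh(n^{2/3})$ per change. We keep this subproblem and replace its
solution.

\begin{thm}\label{thm:grid}
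Offline Dynamic Grid Reachability with $U$ updates on an $n\times n$ grid can be
solved deterministically in time $\Oh((n^2+U)\log^2 n)$.
\end{thm}

\paragraph{Intuition.}
A standard way to process $k$ offline updates, going back to
Eppstein~\cite{Epp94}, is to shrink the instance to size $\Oh(k)$ and then
recurse on the two halves of the update sequence. For this to work, the shrunken
instance must be of a kind that can be shrunk again. Grids and planar digraphs
are unsuitable, since a planar digraph preserving reachability among $k$ vertices
may need $\Omega(k^2)$ vertices~\cite{KW26}.

\paragraph{Our algorithm.}
We work with the obstacles instead of the paths. Consider the cells lying on or
below a monotone path. If a cell is among them, then so is its whole lower right
quadrant. If the cell is also a 0-entry, then so are its left and upper
neighbors. Thus a path exists exactly if these implications do not lead to a
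contradiction (Lemma~\ref{lem:dual}). The implications form a dominance order on
points in the plane, together with some arcs that point upward in this order.

Our key lemma (Lemma~\ref{lem:absorb}) says that any set of upward arcs can be
\emph{absorbed}: after moving the points, dominance alone expresses everything
that was reachable before. So we absorb the arcs that no update touches, discard
the points that are no longer needed, and recurse.

This lemma replaces the block hierarchy of~\cite{BKN21}, its forward and reverse
reachability labels, its two- and three-dimensional range searching, and its
trade-off between chunk updates and queries. The only data structure we need is a
balanced search tree. We also replace the tour of a disk arrangement by a sweep
around one circle at a time, where degeneracies are handled by a tie-breaking
rule. As in the earlier algorithms, parametric search turns the decision
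procedure into an optimization algorithm.

\paragraph{Conditional lower bound.}
We follow the plan of~\cite{BKN21}: a translation encodes four vectors, pairs of
vertices test equalities, and an OR gadget in the style of~\cite{Bri14} selects
one test per dimension. We first rewrite 4-OV as a system of sumset conditions.
After that, one gadget suffices, and it can be checked from one table of
distances.

\subsection{Further related work}

\paragraph{On the ingredients.}
Describing reachability by the dominance order of two depth-first numberings is
due to Kameda~\cite{Kam75}, who did so for a class of planar acyclic graphs.
Lemma~\ref{lem:absorb} carries this idea over to graphs that may be dense and
cyclic. It handles cycles by the backward pass of the Kosaraju--Sharir algorithm
for strong components~\cite{Sha81}. Lemma~\ref{lem:dual} is a version of the
classical duality between monotone paths and chains of obstacles, familiar from
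the study of locked transactions~\cite{LP81}. Sweeping around one circle at a
time is standard in disk placement problems; see~\cite{CL86,ESZ94}. Parametric
search is due to Megiddo~\cite{Meg83}. What we believe to be new is
Lemma~\ref{lem:absorb} and its use for repeated compression.

\paragraph{On dynamic reachability.}
Karczmarz and W{\l}odarczyk~\cite{KW26} also look for a structure that is weaker
than planarity and survives compression. Using VC dimension, they solve offline
reachability in arbitrary $m$-vertex planar digraphs in time $\tOh(m^{0.49})$ per
operation. Their problem is more general than ours, as we only ask about two
fixed corners of a grid. The grid algorithm of~\cite{BKN21} is also a subroutine
for continuous Fr\'echet distances under transformations~\cite{BCD25,BBH25}, and
Theorem~\ref{thm:grid} can be substituted there.

\subsection{Organization}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:algo} derives
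Theorem~\ref{thm:upper} from Theorem~\ref{thm:grid}, which is proved in
Section~\ref{sec:grid}. Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}
and can be read independently.

\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$ and assume $n\ge2$. As usual for this problem, we
work on the real RAM with square roots.

\subsection{Curves, traversals, and Fr\'echet distances}

A \emph{curve} is a sequence of points in $\RR^2$, and $\circ$ denotes
concatenation. A \emph{traversal} of curves $\pi=(\pi_1,\dots,\pi_n)$ and
$\sigma=(\sigma_1,\dots,\sigma_{n'})$ is a sequence of \emph{positions} $(i,j)$
that leads from $(1,1)$ to $(n,n')$ by steps $(1,0)$, $(0,1)$, and $(1,1)$. The
discrete Fr\'echet distance and its version under translation are
\[
\dF(\pi,\sigma)=\min_{T}\max_{(i,j)\in T}\norm{\pi_i-\sigma_j}
\qquad\text{and}\qquad
\delta^*=\min_{\tau\in\RR^2}\dF(\pi,\sigma+\tau),
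\]
where $T$ ranges over traversals and the norm is Euclidean. Repeating the last
vertex of a curve changes neither value, so we may take $n'=n$. A \emph{1-path}
in a matrix $M\in\{0,1\}^{n\times n}$ is a traversal that visits only 1-entries.

\begin{problem}[Offline Dynamic Grid Reachability~\cite{BKN21}]
The input is a matrix $M\in\{0,1\}^{n\times n}$ and a list of $U$ updates, each
of which sets one entry to 0 or 1. For each update, report whether the matrix has
a 1-path after that update.
\end{problem}

\subsection{Hardness assumptions}

In \emph{4-OV} we are given four lists $V_1,\dots,V_4$ of $N$ vectors in
$\{0,1\}^D$. A solution consists of one vector from each list, such that in every
dimension at least one of the four has a zero. The \emph{4-OV Hypothesis} asserts
that for no $\gamma>0$ can this problem be solved in time
$\Oh(N^{4-\gamma}\operatorname{poly}(D))$. Williams's reduction~\cite{Wil05}
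turns a CNF formula with $v$ variables and $D$ clauses into a 4-OV instance with
$N=2^{\lceil v/4\rceil}$. Refuting the 4-OV Hypothesis would therefore solve
CNF-SAT in time $\Oh((2-\gamma')^v\operatorname{poly}(D))$ for some $\gamma'>0$,
and so refute the Strong Exponential Time Hypothesis (SETH).

Refutations of SETH for fixed clause width have recently been announced. They are
not known to rule out the analogous hypothesis for unrestricted clause width
(see~\cite{KPS26}), which is enough for Theorem~\ref{thm:lower}.

\subsection{Sorting networks}

Apart from textbook data structures, our algorithm uses one outside result.
Batcher's network~\cite{Bat68} sorts $m$ elements in $\Oh(\log^2 m)$ rounds, each
of which compares and possibly swaps disjoint pairs of elements. The network can
be constructed in time $\Oh(m\log^2m)$.

\section{Algorithm: Reduction to Grid Reachability}\label{sec:algo}

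Let $q_{ij}=\pi_i-\sigma_j$, so that the distance between $\pi_i$ and
$\sigma_j+\tau$ is $\norm{q_{ij}-\tau}$. We guess which of these $n^2$ points
attains the optimal distance. For such a point $q$ and any $\tau\in\RR^2$, define
the matrix $M^\tau$ by
\begin{equation}\label{eq:halfplane}
M^\tau_{ij}=1
\iff \norm{q_{ij}-\tau}\le\norm{q-\tau}
\iff \norm{q_{ij}-q}^2\le 2\langle q_{ij}-q,\ \tau-q\rangle .
\end{equation}
For $q_{ij}\neq q$ this condition describes a closed half-plane, bounded by the
\emph{bisector} of $q$ and $q_{ij}$. For $q_{ij}=q$ it always holds. Call $\tau$
\emph{feasible for $q$} if $M^\tau$ has a 1-path. The feasible points form a
finite union of intersections of closed sets, hence a closed set. Let $\delta_q$
be the distance from $q$ to this set, with $\delta_q=\infty$ if it is empty.

We have $\delta^*=\min_q\delta_q$. Indeed, if $\tau$ is feasible for $q$, then
$\delta^*\le\norm{q-\tau}$. Conversely, take an optimal translation $\tau$ and an
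optimal traversal $T$, and let $q$ be a point $q_{ij}$ with $(i,j)\in T$ that is
farthest from $\tau$. Then $\tau$ is feasible for $q$ and
$\norm{q-\tau}=\delta^*$.

We prove the following two lemmas, assuming Theorem~\ref{thm:grid}.

\begin{lem}\label{lem:decide}
Given $q$ and $r>0$, we can decide whether $\delta_q\le r$ in time
$\Oh(n^2\log^2n)$.
\end{lem}

\begin{lem}\label{lem:search}
Given $q$, we can compute $\delta_q$ in time $\Oh(n^2\log^5n)$.
\end{lem}

Applying Lemma~\ref{lem:search} to all $n^2$ choices of $q$ proves
Theorem~\ref{thm:upper}.

\subsection{Reduction to Offline Dynamic Grid Reachability}

\begin{proof}[Proof of Lemma~\ref{lem:decide}]
By~\eqref{eq:halfplane}, a feasible point stays feasible when it moves away from
$q$ along a ray starting at $q$. So $\delta_q\le r$ if and only if
$\tau(\theta)=q+r(\cos\theta,\sin\theta)$ is feasible for some
$\theta\in[0,2\pi]$.

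For each position $(i,j)$, the angles $\theta$ with $M^{\tau(\theta)}_{ij}=1$
form at most two disjoint closed intervals. For each interval we create two
\emph{events}: its left end sets the entry to 1, and its right end sets the entry
to 0. Sort the $\Oh(n^2)$ events by angle. Among events of equal angle, put left
ends first, and break the remaining ties by position. (Angles are only compared,
which can be done using coordinates.)

Apply the events in this order to the all-zero matrix. After an event at angle
$\theta$, the current matrix is entrywise at most $M^{\tau(\theta)}$. Moreover,
every $M^{\tau(\theta)}$ occurs, namely after all events at smaller angles and
all left ends at $\theta$. Hence $\delta_q\le r$ if and only if some matrix in
the sequence has a 1-path. Theorem~\ref{thm:grid} decides this in time
$\Oh(n^2\log^2n)$.
\end{proof}

\subsection{Parametric Search}

\begin{proof}[Proof of Lemma~\ref{lem:search}]
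We test whether $\delta_q=0$ by running the quadratic dynamic program on $M^q$.
If not, we maintain numbers $\alpha<\delta_q\le\beta$, starting with $\alpha=0$
and $\beta=\infty$. Given $\Oh(n^2)$ radii, we can \emph{exclude} them, that is,
shrink $(\alpha,\beta)$ until it contains none of them. This takes a sort and a
binary search with $\Oh(\log n)$ calls to Lemma~\ref{lem:decide}, hence time
$\Oh(n^2\log^3n)$.

First exclude, for each bisector, its distance from $q$ and the distance from $q$
to its crossing with the horizontal line through $q$, if there is one. For
$r\in(\alpha,\beta)$, no bisector is now tangent to the circle of radius $r$
around $q$, and none passes through $\tau(0)$. So all these $r$ give the same
list of events. The angle of an event is either fixed at $0$ or $2\pi$, or it
moves continuously within $(0,2\pi)$ and marks a crossing of the circle with a
bisector. Two moving events on the same line coincide always or never. Two moving
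events on different lines can coincide only when $r$ is the distance from $q$ to
the intersection of these lines. Each comparison between events thus has at most
one critical radius. Once this radius is excluded, the outcome of the comparison
is the same for all $r\in(\alpha,\beta)$.

Now sort the events with Batcher's network. In each round, exclude the critical
radii of its $\Oh(n^2)$ comparisons, and then evaluate the comparisons at any
$r\in(\alpha,\beta)$. The $\Oh(\log^2 n)$ rounds take time $\Oh(n^2\log^5n)$.

At the end, all $r\in(\alpha,\beta)$ give the same sorted sequence of events, so
the procedure of Lemma~\ref{lem:decide} returns the same answer for all of them.
This answer is ``no'', because $\alpha<\delta_q$. Therefore $\delta_q=\beta$.
\end{proof}

\section{Grid Reachability via Dominance Orders}\label{sec:grid}

In this section we prove Theorem~\ref{thm:grid}. We restate the problem in terms
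of dominance, prove the key lemma, and then give the recursion.

\subsection{Basic Structures and Definitions}

A \emph{configuration} is a finite set $P$ of \emph{items}, each item $v$ having
a location $(x(v),y(v))$ in the plane. Locations may coincide. We write
$u\preceq v$, and say that $v$ \emph{dominates} $u$, if $x(u)\le x(v)$ and
$y(u)\le y(v)$. An \emph{up-arc} is an arc $u\to v$ with $u\preceq v$. Parallel
up-arcs are allowed and count as different arcs.

For a set $A$ of up-arcs, let $G(P,A)$ be the digraph on $P$ consisting of $A$
and the \emph{down-arcs} $v\to u$ for all $u\preceq v$. The down-arcs are never
stored. Every item reaches itself.

\subsection{Reachability characterization}

Let $P_n=\{0,\dots,n\}\times\{1,\dots,n+1\}$, and place the item $(i,j)$ at
location $(-i,j)$. Thus
\[
(i,j)\preceq(i',j')\iff i\ge i'\text{ and }j\le j'.
\]
Let $s=(n,1)$ and $t=(0,n+1)$. For $M\in\{0,1\}^{n\times n}$, let $A_M$ consist
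of the four up-arcs
\[
s\to(1,1),\qquad s\to(n,n),\qquad (0,1)\to t,\qquad (n,n+1)\to t,
\]
and, for each entry $M_{ij}=0$, the two up-arcs $(i,j)\to(i-1,j)$ and
$(i,j)\to(i,j+1)$.

\begin{lem}\label{lem:dual}
$M$ has a 1-path if and only if $s$ does not reach $t$ in $G(P_n,A_M)$.
\end{lem}

\begin{proof}
Let $T$ be a 1-path, and let $S$ be the set of items dominated by some position
of $T$. Then $S\subseteq[n]^2$ and $s,(1,1),(n,n)\in S$. So neither a down-arc
nor one of the four fixed arcs leaves $S$. Now let $(i,j)\in S$ with $M_{ij}=0$,
say $(i,j)\preceq(a,b)\in T$. At or after $(a,b)$, the path visits some $(i,b')$
with $b'\ge j$. At or before $(a,b)$, it visits some $(a',j)$ with $a'\le i$.
Both inequalities are strict because $(i,j)\notin T$. Hence $(i,j+1)$ and
$(i-1,j)$ lie in $S$. So no arc leaves $S$, and $s$ does not reach $t\notin S$.

Conversely, let $S$ be the set of items reached from $s$, and suppose
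$t\notin S$. The set $S$ is closed downward under $\preceq$ and contains $(1,1)$
and $(n,n)$. It contains neither $(0,1)$ nor $(n,n+1)$, so $S\subseteq[n]^2$.
Call $(i,j)\in S$ \emph{exposed} if $(i-1,j)\notin S$ or $(i,j+1)\notin S$.
Exposed items are 1-entries, since no arc leaves $S$. The item $(1,1)$ is
exposed, so it suffices to find a step from each exposed $(i,j)\ne(n,n)$ to
another exposed item.
\begin{itemize}
\item If $(i,j+1)\in S$, then $(i-1,j)\notin S$ and hence $(i-1,j+1)\notin S$. So
$(i,j+1)$ is exposed.
\item If $(i,j+1)\notin S$, then $i<n$, since otherwise $(i,j+1)\preceq(n,n)$. If
$(i+1,j+1)\in S$, this item is exposed. If not, then $(i+1,j)$, which lies in
$S$, is exposed.\qedhere
\end{itemize}
\end{proof}

\subsection{Absorbing up-arcs}

\begin{lem}[Absorption]\label{lem:absorb}
Let $P$ be a configuration and $A$ a set of up-arcs. In time
$\Oh((|P|+|A|)\log|P|)$ we can compute new locations $(X(v),Y(v))$ such that, for
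all $v,w\in P$,
\[
v\text{ reaches }w\text{ in }G(P,A)
\iff X(v)\ge X(w)\text{ and }Y(v)\ge Y(w).
\]
\end{lem}

\begin{proof}
Run a depth-first search on $G(P,A)$ with the following rules.
\begin{enumerate}[label=(\alph*)]
\item If the stack is empty, start at an undiscovered item of smallest $x$.
\item If the item on top of the stack dominates some undiscovered item, move to
such an item of smallest $x$. Otherwise follow any of its up-arcs to an
undiscovered item. If there is none, the top item is popped and \emph{finished}.
\end{enumerate}
Let $f(v)$ be the time at which $v$ is finished, and put
\[
X(v)=\max\{f(u): v\text{ reaches }u\}.
\]
Define $Y$ by a second search in which $x$ and $y$ exchange roles.

\paragraph{Correctness.}
If $v$ reaches $w$, then clearly $X(v)\ge X(w)$ and $Y(v)\ge Y(w)$. Suppose that
$v$ does not reach $w$. Then $v$ does not dominate $w$, so by symmetry we may
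assume $x(v)<x(w)$. We show that $X(v)<X(w)$.

Consider the moment just before $w$ is finished, and let $w_0,\dots,w_r=w$ be the
stack. Every $w_i$ reaches $w$, so
\begin{equation}\label{eq:stack}
v\text{ reaches no item on the stack.}
\end{equation}
We claim that $v$ has been discovered. Suppose not. Then $x(w_0)\le x(v)$ by~(a).
Let $i$ be the last index with $x(w_i)\le x(v)$, and note that $i<r$.
By~\eqref{eq:stack}, $v$ does not dominate $w_i$, so $y(w_i)>y(v)$. The arc
$w_i\to w_{i+1}$ strictly increases $x$, so it is an up-arc. This gives
\[
x(w_{i+1})>x(v)\qquad\text{and}\qquad y(w_{i+1})\ge y(w_i)>y(v),
\]
that is, $w_{i+1}$ dominates the undiscovered item $v$. By~(b), $w_{i+1}$ is not
about to be finished, so $i+1<r$. But then~(b) also gives $x(w_{i+2})\le x(v)$,
contradicting the choice of~$i$.

So $v$ is discovered, and by~\eqref{eq:stack} it is finished. Each out-neighbor
of a finished item is either finished or on the stack. By~\eqref{eq:stack} and
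induction along paths, every item that $v$ reaches is finished. Hence
$X(v)<f(w)\le X(w)$.

\paragraph{Running time.}
Store the undiscovered items in a balanced search tree ordered by $y$, in which
each node records an item of smallest $x$ in its subtree. For a top item $w$,
find the item of smallest $x$ among those with $y\le y(w)$. If $w$ dominates it,
then it is the item required by~(b). Otherwise $w$ dominates no undiscovered
item. Each step thus discovers or finishes an item using $\Oh(1)$ tree
operations, and each up-arc is scanned once overall.

To obtain $X$, go through the items $u$ by decreasing $f(u)$. If $u$ is
unlabeled, search backward from $u$ through unlabeled items, and label all items
found, including $u$, with $f(u)$. After each such search, every item that
reaches a labeled item is labeled. So each $v$ receives the label $X(v)$.
Unlabeled items dominating a given item are found with the same kind of tree,
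with the coordinates negated. Both passes take time $\Oh((|P|+|A|)\log|P|)$.
\end{proof}

\subsection{Solving Offline Dynamic Grid Reachability}

\begin{lem}\label{lem:offline}
Suppose we are given a configuration $P$, items $s,t\in P$, a set $A$ of up-arcs,
and a list of $k$ updates, each inserting an up-arc into $A$ or deleting one. Let
$m=|P|+|A|+k$. In total time $\Oh(m\log^2m)$ we can report, after each update,
whether $s$ reaches $t$ in $G(P,A)$.
\end{lem}

\begin{proof}
Let $B$ be the set of arcs that occur in the updates. We proceed as follows.
\begin{enumerate}
\item Move the items to the locations that Lemma~\ref{lem:absorb} computes for
$G(P,A\setminus B)$, and replace $A$ by $A\cap B$.
\item Delete all items other than $s$, $t$, and the endpoints of arcs in $B$.
\item If $k=1$, answer directly. Otherwise recurse on the first half of the
updates, starting from $A$. Then recurse on the second half, starting from the
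arc set that results from applying the first half to $A$. Each call receives its
own copy of the configuration.
\end{enumerate}
After step~1, the down-arcs are exactly the transitive closure of the old graph
$G(P,A\setminus B)$. So reachability is unchanged, whichever arcs of $B$ are
present. Each arc $u\to v$ of $B$ is still an up-arc, because $v$ reached $u$ by
a down-arc in the old graph. An item deleted in step~2 is incident only to
down-arcs, and a path can skip it because dominance is transitive. Thus step~3
works on a valid instance with the same answers.

After step~2 the instance has size $\Oh(k)$. Hence every call other than the
first has input size linear in its own number of updates. The first call takes
time $\Oh(m\log m)$, and each of the $\Oh(\log k)$ further levels of the
recursion takes time $\Oh(k\log k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:grid}]
An update of $M$ inserts or deletes at most two arcs of $A_M$. Cut the updates
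into $\lceil U/n^2\rceil$ batches of at most $n^2$ updates. For each batch, apply
Lemma~\ref{lem:offline} to $P_n$ and the arc set $A_M$ at the start of the batch.
This takes time $\Oh(n^2\log^2n)$ per batch, and Lemma~\ref{lem:dual} translates
the answers.
\end{proof}

This completes the proof of Theorem~\ref{thm:upper}.

\section{Conditional Lower Bound}\label{sec:lower}

We now prove Theorem~\ref{thm:lower}. We express 4-OV by clauses on two integers,
build a gadget for one clause, and concatenate the gadgets.

\paragraph{Sumset Clauses.}
A \emph{clause} consists of four sets of integers $A_1,B_1,A_2,B_2$. A vector
$z\in\mathbb{Z}^2$ \emph{satisfies} it if $z_1\in A_1+B_1$ or $z_2\in A_2+B_2$.

Index the vectors of each $V_i$ by $R=\{0,\dots,N-1\}$, and write
$NS=\{Nh:h\in S\}$. For each $k\in\{1,2\}$, create a clause with $A_k=R$,
$B_k=NR$, and the other two sets empty. These two clauses force
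$z=(h_1+Nh_2,\,h_3+Nh_4)$ with $h_1,\dots,h_4\in R$, so that $z$ encodes a choice
of four vectors.

For each dimension, let $Z_i\subseteq R$ index the vectors of $V_i$ that have a
zero in this dimension, and create the clause with
\[
A_k=Z_{2k-1}\cup(R+N^2),\qquad B_k=NR\cup(NZ_{2k}-N^2)\qquad(k=1,2).
\]
The set $A_k+B_k$ is a union of four sumsets. One of them is negative, one lies
in $[N^2,\infty)$, and the other two are $Z_{2k-1}+NR$ and $R+NZ_{2k}$. So a
vector $z$ of the above form satisfies this clause exactly if $h_i\in Z_i$ for
some $i$.

Hence the 4-OV instance has a solution if and only if some $z$ satisfies all
$D+2$ clauses, and any such $z$ lies in $\{0,\dots,N^2-1\}^2$. All sets have
$\Oh(N)$ elements, of absolute value at most $2N^2$, and every clause has a
nonempty set $A_k$.

\paragraph{Clause Gadget.}
Let $\eps=10^{-5}/N^4$ and $\delta=10+\eps/3$. Let $e_1,e_2$ be the standard unit
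vectors, and define
\[
\begin{array}{lll}
w=(-1,-1), & p_1=(5,-6), & p_2=(-6,5),\\
g=(-8,-8), & q_1=(-5,-6), & q_2=(-6,-5),
\end{array}
\qquad o=(0,0).
\]
Note that $p_k-q_k=10e_k$. For a clause $C$, the curve $\pi^C$ is the
concatenation, over $k\in\{1,2\}$ and $a\in A_k$, of the \emph{quadruples}
\[
(w,\ p_k+\eps ae_k,\ -p_k+\eps ae_k,\ -w).
\]
The curve $\sigma^C$ starts with $(o,g)$ and ends with $(-g,o)$. In between, it
lists for all $k\in\{1,2\}$ and $b\in B_k$ the \emph{pairs}
\[
(q_k-\eps be_k,\ -q_k-\eps be_k).
\]
We call these perturbed points \emph{copies} of $\pm p_k$ and $\pm q_k$.

\begin{lem}\label{lem:clause}
Let $\norm\tau\le0.05$.
\begin{enumerate}[label=(\roman*)]
\item If $\tau=\eps z$ and $z\in\{0,\dots,N^2-1\}^2$ satisfies $C$, then
$\dF(\pi^C,\sigma^C+\tau)\le\delta$.
\item If $\dF(\pi^C,\sigma^C+\tau)\le\delta$, then the vector $z$ obtained by
rounding each coordinate of $\tau/\eps$ to a nearest integer satisfies $C$.
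\end{enumerate}
\end{lem}

\begin{proof}
The squared distances between the unperturbed points are as follows. The rows for
$-w,-p_1,-p_2$ are obtained by negating both points.
\[
\begin{array}{c|rrrrrrr}
    & o & g & -g & q_1 & -q_1 & q_2 & -q_2\\\hline
w   & 2 & 98 & 162 & 41 & 85 & 41 & 85\\
p_1 & 61 & 173 & 205 & \mathbf{100} & 144 & 122 & 122\\
p_2 & 61 & 173 & 205 & 122 & 122 & \mathbf{100} & 144
\end{array}
\]
Call a vertex of $\pi^C$ and a vertex of $\sigma^C$ \emph{close} if their
distance is at most $\delta$ after the latter is translated by $\tau$. The
perturbations and $\tau$ change each distance by less than $0.06$. Since
$\sqrt{98}<9.9$ and $\sqrt{122}>11$, entries below 100 give close vertices and
entries above 100 do not. As for the entries equal to 100, the two middle
vertices of the quadruple of $a\in A_k$ are close to the respective vertices of
the pair of $b\in B_k$ if and only if
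\begin{equation}\label{eq:test}
\norm{\pm10e_k+\eps(a+b)e_k-\tau}\le\delta\qquad\text{for both signs.}
\end{equation}

For (i), let $z_k=a+b$ with $a\in A_k$ and $b\in B_k$. Then~\eqref{eq:test}
holds, because the squared norm is at most $100+\eps^2N^4\le\delta^2$. While
$\sigma^C$ waits at $o$, advance $\pi^C$ to the vertex $w$ in the quadruple of
$a$. Next advance $\sigma^C$ to the vertex just before the pair of $b$. Take
three simultaneous steps, which bring $\pi^C$ to $-w$. Finally advance $\sigma^C$
to its last vertex $o$, and then $\pi^C$ to its end. By the table
and~\eqref{eq:test}, this traversal uses only close vertices.

For (ii), take a traversal that uses only close vertices. When $\sigma^C$ is at
$g$, the curve $\pi^C$ must be at a vertex $w$, say in the quadruple of
$a\in A_k$. When $\sigma^C$ is later at $-g$, the curve $\pi^C$ must be at a
vertex $-w$. In between, $\pi^C$ therefore steps from the copy of $p_k$ to the
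copy of $-p_k$ in this quadruple, and $\sigma^C$ is not at $o$. By the table,
$\sigma^C$ is at a copy of $q_k$ before this step and at a copy of $-q_k$ after
it. These two vertices are consecutive, so they form the pair of some $b\in B_k$.
Thus~\eqref{eq:test} holds. Its $k$-th coordinate gives
$|\eps(a+b)-\tau_k|\le\eps/3$, so $z_k=a+b$.
\end{proof}

\paragraph{Final Curves.}
Let $c=(10-10^{-4},0)$. We form $D+4$ \emph{blocks}, each consisting of a piece
of $\pi$ and a piece of $\sigma$. The first block consists of the single vertices
$c$ and $o$. It is followed by the blocks $(\pi^C,\sigma^C)$ for the $D+2$
clauses. The last block consists of the single vertices $-c$ and $o$. Shift both
pieces of the $j$-th block by $(100j,0)$, and concatenate the pieces to obtain
$\pi$ and $\sigma$. These curves have length $\Oh(ND)$ and are built in time
$\Oh(ND)$.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
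Before the shifts, all vertices have norm at most 12. So for $\norm\tau\le0.05$,
vertices from different blocks are never close. For such $\tau$, we thus have
$\dF(\pi,\sigma+\tau)\le\delta$ if and only if the same holds within every block.

Suppose that $z$ satisfies all clauses, and let $\tau=\eps z$. Then
$\norm\tau<10^{-4}$, so $\norm{\pm c-\tau}\le10$, which handles the first and the
last block. Lemma~\ref{lem:clause}(i) handles the others. Hence
$\delta^*\le\delta$.

Conversely, suppose that $\dF(\pi,\sigma+\tau)\le\delta$. Every traversal matches
the two first vertices and the two last vertices, so
$\norm{\pm c-\tau}\le\delta$. The parallelogram law gives
$\norm\tau^2\le\delta^2-\norm c^2<0.05^2$. By Lemma~\ref{lem:clause}(ii), the
rounding of $\tau/\eps$ satisfies all clauses, and the 4-OV instance has a
solution.

An $\Oh(n^{4-\gamma})$-time algorithm for $\delta^*$ would therefore solve 4-OV
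in time $\Oh((ND)^{4-\gamma})$.
\end{proof}

\section{Conclusion}

We have computed the discrete Fr\'echet distance under translation in the plane
in time $\tOh(n^4)$, which under the 4-OV Hypothesis is optimal up to a factor
$n^{o(1)}$. The proof rests on the fact that two-dimensional dominance orders are
closed under absorbing upward arcs. Two questions remain. (1)~Can
corner-to-corner reachability in a grid be maintained in polylogarithmic time
when the updates arrive online? (2)~Is there a similar representation for
reachability between arbitrary vertices of a planar digraph? This would bear on
the subpolynomial offline bound sought in~\cite{KW26}.

\end{document}
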